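\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hK}{\widehat K}
\newcommand{\tC}{\widetilde C}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\tx}{\widetilde x}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
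\title[Superabundance of curves in abelian varieties]{Superabundance and interpolation\\ of curves in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the superabundance of families of curves in abelian varieties by means of tropical curves.
Suppose that a curve of geometric genus $g$ passes through $m$ general points of an $r$-dimensional subvariety of a very general abelian variety, or of a very general Jacobian, whose dimension is large relative to $r$.
We prove that $g-1\ge(2^{r-1}-1)m$.
This is a special case of an inequality for arbitrary families of curves.
The coefficient is optimal for $r=2$, and for hyperelliptic Jacobians the optimal coefficient is exponential in $r$.
We also show that on a very general abelian variety of dimension $n\ge3$, a curve of genus $g$ contains at most $3\cdot2^{-n/2}(g-1)$ points of a subgroup generated by very general points, whatever its rank.
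\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Interpolation problem}
Curves of genus $g$ in an abelian surface move in $g$-dimensional families, so one can ask them to pass through $g$ general points.
Nishinou \cite{N} counted such curves by tropical curves in a real torus, after determining which 3-valent tropical curves are realizable in a Mumford degeneration \cite{M1}.
He singled out superabundance as the main difficulty in higher dimensions.

The difficulty is already present on the algebraic side.
The normal bundle of an immersed curve of genus $g$ in an abelian variety of dimension $n$ has Euler characteristic $(n-3)(1-g)$.
For $n\ge4$ this is negative, and yet there are families of curves of arbitrarily large dimension.
So a question comes before any enumeration: how many point conditions can curves of genus $g$ satisfy?

First order deformation theory says little about this.
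If the curves pass through $m$ general points, then the normal sheaf, twisted down by $m-1$ points, is generically generated by its sections.
This gives only
\[
2g-2\ge(n-1)(m-1).
\]
We show that the genus needed for each point is in fact exponential in the number of directions in which the point moves.

This uses more than the triviality of the canonical bundle.
Let $Y\subset\bbP^{n+1}$ be a smooth hypersurface of degree $n+2$, and project it to $\bbP^n$.
The preimages of general rational curves of degree $m$ pass through $m$ general points of $Y$, and their genus is at most $(n+1)(n+2)m/2$.
Nor is the phenomenon explained by a lack of curves of small genus, since it also occurs on Jacobians.
Its source is the translation by which the two boundary components of a rank one Mumford degeneration are glued.

\subsection{Main results}
Let $A$ be a complex abelian variety, and let
\[
Z\subset A^m
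\]
be an irreducible subvariety.
Let $Z_i$ be its projection to the first $i$ factors, and put
\[
r_i=\dim Z_i-\dim Z_{i-1},\qquad \dim Z_0=0.
\]
Thus, for general $(x_1,\dots,x_m)\in Z$, the point $x_i$ moves in $r_i$ directions while $x_1,\dots,x_{i-1}$ stay fixed.

\begin{defin}
We say that $Z$ is \emph{interpolated in genus $g$} if, for very general $(x_1,\dots,x_m)\in Z$, there is an irreducible curve in $A$ of geometric genus at most $g$ which contains $x_1,\dots,x_m$.
\end{defin}

No condition is imposed on the degree or on the singularities of the curve.

\begin{thm}\label{thm:main}
Let $r\ge2$, and let $A$ be one of the following:
\begin{enumerate}
\item[(a)] a very general polarized abelian variety of dimension $n\ge4r$;
\item[(b)] the Jacobian of a very general curve, or of a very general hyperelliptic curve, of genus $n\ge r2^{r-1}$.
\end{enumerate}
If $Z\subset A^m$ is interpolated in genus $g$, then
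\[
g-1\ \ge\ \sum_{i\,:\,r_i\ge2}\bigl(2^{\min(r_i,r)-1}-1\bigr).
\]
\end{thm}

Taking $Z=X^m$, we obtain the following.

\begin{cor}\label{cor:X}
Let $A$ and $r$ be as in Theorem \ref{thm:main}, and let $X\subset A$ be any irreducible subvariety of dimension at least $r$.
If $m$ general points of $X$ lie on an irreducible curve of geometric genus $g$, then
\[
g-1\ge(2^{r-1}-1)\,m.
\]
\end{cor}

The theorem also shows that highly superabundant families come from subvarieties of small dimension.

\begin{cor}\label{cor:family}
Let $A$ and $r$ be as in Theorem \ref{thm:main}.
Consider an irreducible family of irreducible curves of geometric genus $g$ in $A$.
Fix
\[
\Bigl\lfloor\frac{g-1}{2^{r-1}-1}\Bigr\rfloor
\]
general points on a general member.
Then the members through these points sweep out a locus of dimension less than $r$.
\end{cor}

For $r=2$ the coefficient in Corollary \ref{cor:X} is optimal.
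For general $r$ it cannot be replaced by a number larger than $r^24^{r-1}$, see Subsection \ref{subsec:sharp}.

On a very general abelian variety, we can also allow the points to satisfy arbitrary linear relations.

\begin{thm}\label{thm:group}
Let $A$ be a very general polarized abelian variety of dimension $n\ge3$.
Let $G\subset A$ be the subgroup generated by the coordinates of a very general point of $A^t$, for any $t\ge0$.
Then every irreducible curve $C\subset A$ of geometric genus $g$ satisfies
\[
\#(C\cap G)\ \le\ 3\cdot2^{-n/2}\,(g-1).
\]
In particular, a curve through $m$ very general points of $A$ has $g-1\ge2^{n/2}m/3$.
\end{thm}

\begin{rem}
These results are necessary conditions for the existence of curves.
We do not obtain a realization criterion or a correspondence theorem in dimension $n\ge3$.
The optimal coefficient in the last statement of Theorem \ref{thm:group} also remains open.
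Complete intersections of $n-1$ divisors in a high multiple of a principal polarization give curves with $g/m$ tending to $(n-1)\,n!/2$.
Finally, our proof needs degenerations, and we do not know whether a bound like Corollary \ref{cor:X} holds on every abelian variety.
\end{rem}

\subsection{Related works}
Chen, Lazarsfeld and Moretti \cite{CLM} recently studied the least genus of curves through $m$ general points of a smooth projective variety.
They prove a lower bound for all varieties of non-negative Kodaira dimension, and determine the asymptotics for hypersurfaces.
By the example above, a bound of that generality cannot be exponential in the dimension.

Curves of small genus on very general abelian varieties were studied by Pirola \cite{P} and by Bardelli, Ciliberto and Verra \cite{BCV}.
Pirola's lower bound for the genus is quadratic in $n$.
Our proof of Theorem \ref{thm:main}(a) uses the exponential one given by Proposition \ref{prop:group} for a single point.
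For very general Jacobians, it is known that curves of genus less than $2n-1$ deform only by translations, see \cite[Section 2]{Ma}.

Our method has two sources.
The use of rank one degenerations and their extension classes to restrict curves goes back to Bardelli and Pirola \cite{BP}, and was developed by Marcucci \cite{Ma}.
The decomposition of a tropical curve into floors and elevators is due to Brugall\'e and Mikhalkin \cite{BM}.
It was adapted to abelian surfaces by Blomme \cite{Bl}, see also \cite{BC}.
Here we iterate this decomposition in higher dimensions.
When the extension classes are independent, an elevator through a marked point produces two distinct marked points for the next step.

\subsection{Notation}
In the proofs, $K$, $K_0$, $K_1,\dots$ denote algebraically closed fields of finite transcendence degree over $\bbQ$.
A \emph{valuation} is non-trivial, real valued, and trivial on $\bbQ$.
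The value group $v(K^\times)$ is then a countable $\bbQ$-vector space, and the residue field is again a field of the above kind.
A valuation extends to every larger field.
The completion of $K$ is denoted by $\hK$.
Analytic spaces are those of Berkovich \cite{Be}.

A \emph{parametrized curve} in $A$ is a non-constant map from a smooth connected projective curve to $A$.

A principally polarized abelian variety $A$ over $K$ is \emph{generic} if its moduli point is the generic point of the moduli space over $\bbQ$.
Such an $A$ is simple.
Let $K_A\subset K$ be the algebraic closure of its field of moduli.
Points $x_1,\dots,x_t\in A(K)$ are \emph{independent} if
\[
\trdeg_{K_A}K_A(x_1,\dots,x_t)=t\dim A.
\]
The conclusions of Theorems \ref{thm:main}(a) and \ref{thm:group} can be checked after pushing forward by an isogeny.
So we may assume that the polarization is principal.
We then take ``very general'' to mean generic for $A$, and independent for the generators of $G$.

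\section{Tropicalization of curves in rank one degenerations}\label{sec:trop}

In this section, we attach to a curve in a degenerating abelian variety of dimension $n$ a collection of curves in an abelian variety of dimension $n-1$.
The result is Proposition \ref{prop:floor}.

\subsection{Uniformization}
Let $v$ be a valuation on $K$ with residue field $\kappa$.
We say that an abelian variety $A$ over $K$ has \emph{rank one reduction} if its semi-abelian reduction is an extension of an abelian variety $A'$ over $\kappa$ by $\Gm$.
We recall the Raynaud uniformization in this case, see \cite{BL3} and \cite[Section 4]{BR}.

There is an extension of algebraic groups over $\hK$
\[
0\to\Gm\to E\to B\to0,
\]
where $B$ has a formal abelian model $\mathfrak B$ with special fiber $A'$.
There is also a homomorphism
\[
\pi\colon E^{\an}\to A^{\an},
\]
which is a topological covering with kernel $\bbZ u$, where $u\in E(\hK)$.
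We have two maps
\[
\hgt\colon E^{\an}\to\bbR,\qquad \rho\colon E^{\an}\to B^{\an}\to A'.
\]
The first is the tropicalization map, which we call the \emph{height}, and the second is the reduction map.
They have the following properties.
\begin{itemize}
\item The domain $\hgt^{-1}(0)$ is the generic fiber of a formal $\Gm$-torsor over $\mathfrak B$.
Over a formal open set on which this torsor is trivial, $\hgt$ is the valuation of the fiber coordinate of $E$.
\item They induce homomorphisms $E(\hK)\to v(K^\times)$ and $E(\hK)\to A'(\kappa)$.
\item They are compatible with extensions of the valued field.
\end{itemize}
Every $x\in A(K)$ has a lift $\tx\in E(\hK)$, unique modulo $\bbZ u$.
We put
\[
\ell=\hgt(u)>0,\qquad b=\rho(u)\in A'(\kappa),
\]
and call $b$ the \emph{shift}.
If $A$ is principally polarized, then so is $A'$, and $\pm b$ corresponds under this polarization to the extension class of the semi-abelian reduction \cite[Chapters II, III]{FC}.

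For a parametrized curve $f\colon C\to A$, let
\[
\tC=C^{\an}\times_{A^{\an}}E^{\an}.
\]
This is a covering of $C^{\an}$ with group $\bbZ u$.
We write $\hgt$ and $\rho$ also for the induced maps on $\tC$.

\begin{lem}\label{lem:unbounded}
If $A$ is simple, then $\hgt$ maps every connected component of $\tC$ onto $\bbR$.
\end{lem}
\begin{proof}
It suffices to show that the stabilizer of a component in $\bbZ u$ is non-zero, since then $\hgt$ is unbounded on it in both directions.
If the stabilizer is zero, then $f$ lifts to a map $C^{\an}\to E^{\an}$, which is algebraic by GAGA.
A translate of its image generates an abelian subvariety $H\subset E$.
As $H\cap\Gm$ is finite, we have $\dim H<\dim A$.
The image of $H$ in $A$ is therefore a non-zero proper abelian subvariety, a contradiction.
\end{proof}

\subsection{Floors and elevators}
Given parametrized curves $f_a\colon C_a\to A'$, $a=1,\dots,M$, and a coset $c\in A'(\kappa)/\bbZ b$, an \emph{incidence} of $c$ is a pair $(a,y)$ with
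\[
y\in c\cap f_a(C_a).
\]

\begin{prop}\label{prop:floor}
Assume that $A$ is simple and has rank one reduction, and that $b$ has infinite order.
Let $f\colon C\to A$ be a parametrized curve over $K$.
Then there are parametrized curves $f_a\colon C_a\to A'$ and real numbers $\eta_a$, for $a=1,\dots,M$ with $M\ge1$, and a finite set $T\subset A'(\kappa)/\bbZ b$, with the following properties.
\begin{enumerate}
\item We have
\[
g(C)-1\ \ge\ \sum_{a=1}^M\bigl(g(C_a)-1\bigr)+\#T.
\]
\item The set $T$ is not empty, and each of its elements has at least two incidences.
\item Let $\tx$ be a lift of a point of $f(C(K))$.
Then $\rho(\tx)+\bbZ b$ has at least one incidence.
If $\hgt(\tx)\notin\eta_a+\bbZ\ell$ for all $a$, then $\rho(\tx)+\bbZ b$ belongs to $T$.
\end{enumerate}
\end{prop}

We call $C_1,\dots,C_M$ the \emph{floors} of $C$, and $\eta_a$ the height of $C_a$.

\begin{proof}
We first choose a model.
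Cover $C^{\an}$ by finitely many strictly affinoid domains over which $\tC\to C^{\an}$ splits, and choose a section over each.
By Raynaud's theory of formal models \cite{BL2}, there is a formal model of $C$ in which these domains are formal open sets and the resulting maps to $B^{\an}$ extend to maps to $\mathfrak B$.
The maps given by the other sections differ from these by translations, so they extend as well.
Every formal model of $C$ is dominated by a semistable one with smooth components \cite{BL1,BPR}.
Fix such a model, and let $\Gamma\subset C^{\an}$ be its skeleton.

The covering $\tC\to C^{\an}$ is induced by a covering of graphs $\tG\to\Gamma$.
Let $\tau\colon\tC\to\tG$ be the retraction.
We get a semistable formal model of $\tC$ with dual graph $\tG$, and a map from its special fiber to $A'$.
For a vertex $V$ of $\tG$, let
\[
f_V\colon C_V\to A'
\]
be the restriction of this map to the corresponding component.
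Translation by $u$ adds $b$ to these maps and adds $\ell$ to the heights.

Call $V$ a \emph{floor vertex} if $f_V$ is not constant.
An \emph{elevator} is a connected component of the complement of the floor vertices in the topological space $\tG$.
An \emph{end} of an elevator is a half-edge in it which is attached to a floor vertex.
All the nodes and components belonging to an elevator $P$ are mapped to a single point
\[
y_P\in A'(\kappa).
\]
If $P$ has an end at $V$, then $y_P\in f_V(C_V)$.

We have $y_{P+ku}=y_P+kb$.
Since $b$ has infinite order, the stabilizer of $P$ is trivial.
Thus $P$ is mapped homeomorphically into $\Gamma$, and has finitely many edges.
By Lemma \ref{lem:unbounded}, the components of $\tG$ are infinite.
Hence there are floor vertices, and every elevator has at least one end.

The open set $\tau^{-1}(P)$ is mapped by $\rho$ to the point $y_P$.
So on this set, $\hgt$ is the valuation of an invertible analytic function.
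By the slope formula (\cite{BPR}, and \cite{Th} for the analytic case), $\hgt$ factors through $P$, is affine on each edge, and its outgoing slopes sum to zero at each vertex of $P$.
The maximum principle now gives the following statement.
\begin{quote}
$(*)$\quad If all the ends of $P$ are at the same floor vertex $V$, then $\hgt$ is constant on $P$, with value $\hgt(V)$.
\end{quote}
Moreover, $\hgt$ is constant on $\tau^{-1}(V)$ for each floor vertex $V$.
Indeed, $\tau^{-1}(V)$ is covered by affinoid domains containing $V$, with smooth irreducible reduction, on which $\hgt$ is the valuation of a unit.
Such a unit has constant absolute value.

Choose representatives $V_1,\dots,V_M$ of the floor vertices modulo $\bbZ u$.
Put $f_a=f_{V_a}$ and $\eta_a=\hgt(V_a)$.
Let $T$ be the set of the cosets $y_P+\bbZ b$, where $P$ runs over the elevators which have ends at two distinct floor vertices of $\tG$.

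To prove (1), we use the formula
\[
g(C)-1=\sum_{V\in V(\Gamma)}\bigl(g(C_V)-1\bigr)+\#E(\Gamma).
\]
An elevator with $k$ vertices and $e$ ends has at least $k+e-1$ edges.
This includes the case of an open edge, where $k=0$ and $e=2$.
So each orbit of elevators contributes at least $e-1\ge0$ to the right hand side.
At least $\#T$ orbits have $e\ge2$, and (1) follows.

If $T$ were empty, then by $(*)$ the height would be locally constant, contrary to Lemma \ref{lem:unbounded}.
Suppose that $P$ has ends at distinct floor vertices $V_a+ku$ and $V_{a'}+k'u$.
Then
\[
(a,\,y_P-kb),\qquad(a',\,y_P-k'b)
\]
are incidences of $y_P+\bbZ b$.
They are distinct, because $(a,k)\ne(a',k')$ and $b$ has infinite order.
This proves (2).

Finally, let $p\in\tC(\hK)$ be a point over $\tx$.
If $\tau(p)$ is a floor vertex $V$, then $\rho(\tx)\in f_V(C_V)$ and $\hgt(\tx)=\hgt(V)$, so (3) holds.
Otherwise $\tau(p)$ lies in an elevator $P$, and $\rho(\tx)=y_P$.
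Any end of $P$ gives an incidence.
If $y_P+\bbZ b\notin T$, then $(*)$ shows that $\hgt(\tx)$ is the height of a floor vertex.
This proves (3).
\end{proof}

\section{Construction of degenerations with generic heights}\label{sec:val}

To apply Proposition \ref{prop:floor}, we need valuations for which the marked points have different heights, while their reductions keep as much freedom as possible.
The goal of this section is to construct them.

\subsection{Prescribing the height of a point}
The next lemma is a variant of the dimension theorem of Bieri and Groves \cite{BG}.

\begin{lem}\label{lem:height}
Let $K_0\subset K$, and let $A$ be a simple abelian variety over $K_0$.
Let $v$ be a valuation on $K_0$, with residue field $\kappa_0$, at which $A$ has rank one reduction.
Let $x\in A(K)$ satisfy $\trdeg_{K_0}K_0(x)=d\ge1$.
Then $v$ has an extension to $K$ for which the lifts $\tx$ of $x$ satisfy
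\[
\hgt(\tx)\notin v(K_0^\times),\qquad
\trdeg_{\kappa_0}\kappa_0\bigl(\rho(\tx)\bigr)\ge d-1.
\]
\end{lem}
\begin{proof}
Let $X\subset A$ be the closure of $x$ over $K_0$.
It is geometrically integral of dimension $d$.
Choose a real number $\eta\notin v(K_0^\times)$.
Choose a complete algebraically closed extension $L$ of $\hK_0$ containing an element $q$ of valuation $\eta$.

Since $X$ contains a curve, Lemma \ref{lem:unbounded} shows that $\pi^{-1}(X_L^{\an})$ meets $\hgt^{-1}(\eta)$.
Translation by $q\in\Gm(L)$ identifies $\hgt^{-1}(0)$ with $\hgt^{-1}(\eta)$, and preserves $\rho$.
So $\hgt^{-1}(\eta)$ is the generic fiber of a formal scheme whose special fiber is a $\Gm$-torsor over $A'$, with scalars extended to the residue field of $L$.

Let $U$ be the generic fiber of a formal affine open subset such that
\[
Y=U\cap\pi^{-1}(X_L^{\an})
\]
is not empty.
Then $Y$ is a closed analytic subspace of $U$ of pure dimension $d$.
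The reduction of $Y$ has dimension $d$, and its map to the reduction of $U$ is finite \cite[Section 6.3]{BGR}.
Take a point of $Y$ over the generic point of a $d$-dimensional component of its reduction \cite[Proposition 2.4.4]{Be}.
The image of this point under $\rho$ has closure of dimension at least $d-1$.

Let $\xi$ be the image of this point in the space $E^{\an}$ over $\hK_0$.
Then $\hgt(\xi)=\eta$, and the closure of $\rho(\xi)$ in $A'$ has dimension at least $d-1$.
The completed residue field $\mathcal H(\xi)=\mathcal H(\pi(\xi))$ therefore has $\eta$ in its value group, and its residue field has transcendence degree at least $d-1$ over $\kappa_0$.
By Abhyankar's inequality, $\pi(\xi)$ lies over the generic point of $X_{\hK_0}$.
Hence it defines a valuation on $K_0(X)=K_0(x)$, for which $\xi$ gives a lift of $x$.
Any extension of this valuation to $K$ has the required properties.
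These do not depend on the lift, since $\ell\in v(K_0^\times)$ and $b\in A'(\kappa_0)$.
\end{proof}

\begin{prop}\label{prop:generic}
Let $A$ be a generic principally polarized abelian variety of dimension $n\ge2$ over $K$, and let $x_1,\dots,x_t\in A(K)$ be independent.
Then there is a valuation on $K$ at which $A$ has rank one reduction, such that
\begin{enumerate}
\item $A'$ is generic,
\item the points $b,\rho(\tx_1),\dots,\rho(\tx_t)$ of $A'$ are independent, and
\item the numbers $\ell,\hgt(\tx_1),\dots,\hgt(\tx_t)$ are linearly independent over $\bbQ$.
\end{enumerate}
\end{prop}
\begin{proof}
In Mumford's partial compactification of the moduli space, the boundary is an irreducible divisor.
It parametrizes the pairs $(A',\pm b)$, where $A'$ is a principally polarized abelian variety of dimension $n-1$ and $b\in A'$, see \cite[Section 1]{M2} and \cite{FC}.
Extend the valuation of this divisor to $K_A$.
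Then $A$ has rank one reduction, $A'$ is generic, and $b$ is a generic point of $A'$ over $K_{A'}$.

Let $K_i$ be the algebraic closure of $K_A(x_1,\dots,x_i)$ in $K$.
Extend the valuation from $K_{i-1}$ to $K_i$ by applying Lemma \ref{lem:height} to $x_i$, with $d=n$.
Finally, extend it arbitrarily to $K$.
The two conclusions of the lemma give (3) and (2), respectively.
\end{proof}

\subsection{Chains of degenerations}

\begin{defin}\label{def:chain}
A \emph{chain of length $s$} consists of simple abelian varieties $A_j$ over fields $K_0^{(j)}$ and subgroups $\Lambda_j\subset A_j(K_0^{(j)})$, for $j=0,\dots,s$, such that $\Lambda_0=0$ and the following hold for $j<s$.
\begin{enumerate}
\item The field $K_0^{(j)}$ carries a valuation with residue field $K_0^{(j+1)}$, at which $A_j$ has rank one reduction with abelian part $A_{j+1}$.
\item The map $\rho$ restricts to an isomorphism $\pi^{-1}(\Lambda_j)\to\Lambda_{j+1}$.
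\end{enumerate}
\end{defin}

Condition (2) says that the successive shifts remain linearly independent under specialization.
In particular, each shift has infinite order.

\begin{prop}\label{prop:chain}
Let $A$ be a generic principally polarized abelian variety of dimension $n$, or the Jacobian of the generic curve or of the generic hyperelliptic curve of genus $n$.
Regard $A$ as defined over the algebraic closure of the function field of the corresponding moduli space.
Then for every $s\le n-2$ there is a chain of length $s$ with $A_0=A$, in which $A_j$ is of the same kind and has dimension $n-j$.
\end{prop}
\begin{proof}
All these abelian varieties are simple.
In the first case, we apply Proposition \ref{prop:generic} repeatedly, the group $\Lambda_j$ being generated by $j$ independent points.

In the second case, let $(D_j;p_1,q_1,\dots,p_j,q_j)$ be the geometric generic point of $\mathcal M_{n-j,2j}$, and let $K_0^{(j)}$ be its field.
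Let $A_j$ be the Jacobian of $D_j$, and let $\Lambda_j$ be generated by the classes $[p_a-q_a]$.
Each of these classes varies with its own pair of points, so $\Lambda_j$ is free of rank $j$.
Take the valuation given by the boundary divisor of irreducible nodal curves.
The normalization of the special fiber is $D_{j+1}$, and the two branches of the node are $p_{j+1}$ and $q_{j+1}$.
The shift is $\pm[p_{j+1}-q_{j+1}]$, see \cite[Section 2.1]{Ma}.
The marked points specialize to smooth points of an irreducible curve.
So for $a\le j$, the class $[p_a-q_a]$ has a lift of height zero, whose reduction is the class $[p_a-q_a]$ on $D_{j+1}$.
This proves condition (2).

In the hyperelliptic case, take the generic curve $y^2=F(x)$ of genus $n-j$ with generic points $p_1,\dots,p_j$, and let $q_a$ be the conjugate of $p_a$.
Use the valuation given by the collision of two roots of $F$.
The branches of the node form a generic conjugate pair, and the same argument applies.
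\end{proof}

\section{Points of generic subgroups: Proof of Theorem \ref{thm:group}}

Define a non-decreasing function $w$ on the non-negative integers by
\[
w(0)=w(1)=1,\qquad w(2)=\sqrt2,\qquad w(k)=\frac{2k}3\quad(k\ge3).
\]
For all $k\ge0$ it satisfies
\begin{equation}\label{eq:w}
w(k)\ge\frac{2k}3,\qquad w(k)\ge\frac{\sqrt2}{3}(k+1).
\end{equation}
The data in Theorem \ref{thm:group} are defined over some field $K\subset\bbC$.
So the theorem follows from the first inequality in \eqref{eq:w} and the next proposition.

\begin{prop}\label{prop:group}
Let $A$ be a generic principally polarized abelian variety of dimension $n\ge3$ over $K$.
Let $G\subset A(K)$ be generated by independent points.
If the image of a parametrized curve $f\colon C\to A$ contains $k$ distinct points of $G$, then
\[
g(C)-1\ \ge\ 2^{(n-2)/2}\,w(k).
\]
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:generic} to the generators $x_1,\dots,x_t$ of $G$.
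Let $G'\subset A'(\kappa)$ be generated by the independent points $b,\rho(\tx_1),\dots,\rho(\tx_t)$.
Distinct points of $G$ have distinct heights modulo $\bbZ\ell$, and distinct reductions in $G'/\bbZ b$.

Let $C_1,\dots,C_M$ and $T$ be as in Proposition \ref{prop:floor}.
At most $M$ of the $k$ given points have the height of a floor modulo $\bbZ\ell$.
Each of these gives at least one incidence.
Each of the others gives an element of $T$, and so at least two incidences.
Therefore $\#T\ge k-M$, and there are integers $k_a$ such that $f_a(C_a)$ contains $k_a$ distinct points of $G'$ and
\begin{equation}\label{eq:double}
\sum_{a=1}^M(k_a+1)\ge2k.
\end{equation}

We argue by induction on $n$.
If $n=3$, then $A'$ is a simple abelian surface, so $g(C_a)\ge2$.
Proposition \ref{prop:floor}(1) gives
\[
g(C)-1\ge M+(k-M)=k.
\]
We also have $g(C)-1\ge2$, since $A$ is simple.
As $\max(2,k)\ge\sqrt2\,w(k)$, the claim holds for $n=3$.

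Let $n\ge4$.
Suppose first that $M=1$ and $k\le1$.
By Proposition \ref{prop:floor}(2), the curve $f_1(C_1)$ contains two distinct points which differ by a multiple of $b$.
A translate of it then contains two points of $G'$.
By induction,
\[
g(C)-1\ge g(C_1)-1\ge2^{(n-3)/2}w(2)=2^{(n-2)/2}w(k).
\]

In the remaining cases, by induction and Proposition \ref{prop:floor}(1), it suffices to show that
\[
\sum_{a=1}^Mw(k_a)\ge\sqrt2\,w(k).
\]
If $k\ge3$, then \eqref{eq:w} and \eqref{eq:double} show that the sum is at least $2\sqrt2\,k/3$, as required.
If $k\le2$, the right hand side is at most $2$, which settles the case $M\ge2$.
Finally, if $k=2$ and $M=1$, then $k_1\ge3$ by \eqref{eq:double}, so $w(k_1)\ge2$.
\end{proof}

\section{Bound on superabundance: Proof of Theorem \ref{thm:main}}

\subsection{Outline of the proof}
We degenerate the curve along a chain, replacing it by its floors at each step.
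A marked point which does not have the height of a floor lies on an elevator with two ends.
This elevator contributes one to the genus, and leaves two marked points on the floors.
The new points move in one direction fewer than the old one.
So a point which moves in $r_i$ directions contributes
\[
1+2+\dots+2^{r_i-2}=2^{r_i-1}-1
\]
in total.
The process is interrupted when a descendant of the point has the height of a floor.
However, a floor can do this for only one of the original points, and the genus of the floors makes up for the loss.

\subsection{The inequality for a chain}

\begin{thm}\label{thm:chain}
Let $r\ge2$, and let $(A_j,\Lambda_j)$ be a chain of length $r-1$.
Assume that every parametrized curve $D$ in $A_{r-1}$, over any algebraically closed extension of its field, satisfies
\begin{equation}\label{eq:gamma}
g(D)-1\ \ge\ (r-1)(2^{r-1}-1).
\end{equation}
Let $K_0=K_0^{(0)}\subset K$.
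Let $f\colon C\to A_0$ be a parametrized curve over $K$, and let $x_1,\dots,x_m\in f(C(K))$.
Let $d_1,\dots,d_m$ be integers with $2\le d_i\le r$ such that
\[
\trdeg_{K_0(x_1,\dots,x_{i-1})}K_0(x_1,\dots,x_i)\ge d_i.
\]
Then
\[
g(C)-1\ \ge\ \sum_{i=1}^m\bigl(2^{d_i-1}-1\bigr).
\]
\end{thm}
\begin{proof}
Call an index $i$ \emph{active at level $j$} if $j\le d_i-2$.

\smallskip
\noindent\emph{Step 1: the valuations.}
For $j=0,\dots,r-1$, we construct fields
\[
K_0^{(j)}\subset K_1^{(j)}\subset\dots\subset K_m^{(j)}\subset K^{(j)}
\]
and points $x_i^{(j)}\in A_j(K_i^{(j)})$ such that
\begin{equation}\label{eq:tower}
\trdeg_{K_{i-1}^{(j)}}K_{i-1}^{(j)}\bigl(x_i^{(j)}\bigr)\ge d_i-j.
\end{equation}
For $j=0$, put $K^{(0)}=K$ and $x_i^{(0)}=x_i$, and let $K_i^{(0)}$ be the algebraic closure of $K_0(x_1,\dots,x_i)$.

Given these data at level $j<r-1$, we extend the valuation of $K_0^{(j)}$ along the tower.
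For the step from $K_{i-1}^{(j)}$ to $K_i^{(j)}$, we apply Lemma \ref{lem:height} to $x_i^{(j)}$ if $i$ is active at level $j$, and take any extension otherwise.
The last step, to $K^{(j)}$, is also arbitrary.
The fields at level $j+1$ are the residue fields.
Choose lifts of the points, and put $x_i^{(j+1)}=\rho(\tx_i^{(j)})$.
Then \eqref{eq:tower} holds at level $j+1$.
This follows from the lemma for active $i$, and is trivial for the other indices.

Consider the cosets
\[
S_i^{(j)}=x_i^{(j)}+\Lambda_j.
\]
The map $\rho$ sends $\pi^{-1}(S_i^{(j)})$ onto $S_i^{(j+1)}$.
Let $b$ be the shift at level $j$.
For indices active at level $j$, we have the following.
\begin{enumerate}
\item[(i)] If $i\ne i'$, no lift of a point of $S_i^{(j)}$ has the same height as a lift of a point of $S_{i'}^{(j)}$.
\item[(ii)] The cosets $\rho(\tx)+\bbZ b$ attached to the pairs $(i,x)$ with $x\in S_i^{(j)}$ are pairwise distinct.
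\end{enumerate}
Indeed, let $i<i'$.
The heights coming from $S_i^{(j)}$ lie in the value group of $K_{i'-1}^{(j)}$, and those coming from $S_{i'}^{(j)}$ do not.
This gives (i).
Likewise, the points of $S_i^{(j+1)}$ are defined over $K_{i'-1}^{(j+1)}$.
Those of $S_{i'}^{(j+1)}$ are not, by \eqref{eq:tower} and the inequality $d_{i'}-j-1\ge1$.
This gives (ii) for different indices.
For equal indices, (ii) follows from Definition \ref{def:chain}(2).

\smallskip
\noindent\emph{Step 2: the floors.}
We define finite collections $\mathcal F_j$ of parametrized curves in $A_j$ over $K^{(j)}$.
Let $\mathcal F_0=\{C\}$.
For $D\in\mathcal F_j$ with $j<r-1$, Proposition \ref{prop:floor} gives the floors of $D$ and a set $T_D$.
Let $\mathcal F_{j+1}$ be the disjoint union, over $D\in\mathcal F_j$, of the collections of floors of $D$.
Put $M=\#\mathcal F_{r-1}$.
Every curve has at least one floor, so $\#\mathcal F_j\le M$ for all $j$.
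Applying Proposition \ref{prop:floor}(1) at each level, and then \eqref{eq:gamma}, we obtain
\begin{equation}\label{eq:genus}
g(C)-1\ \ge\ M(r-1)(2^{r-1}-1)+\sum_{j=0}^{r-2}\sum_{D\in\mathcal F_j}\#T_D.
\end{equation}

Call an index $i$ \emph{lost} if, for some level $j$ at which it is active, a lift of a point of $S_i^{(j)}$ has the height of a floor in $\mathcal F_{j+1}$.
By (i), each floor causes the loss of at most one index.
So at most $(r-1)M$ indices are lost.
Since $d_i\le r$, we have
\begin{equation}\label{eq:lost}
M(r-1)(2^{r-1}-1)\ \ge\sum_{i\text{ lost}}\bigl(2^{d_i-1}-1\bigr).
\end{equation}

\smallskip
\noindent\emph{Step 3: the doubling.}
Let $N_i^{(j)}$ be the number of pairs $(D,x)$, where $D\in\mathcal F_j$ and $x$ is a point of $S_i^{(j)}$ in the image of $D$.
Then $N_i^{(0)}\ge1$.

Suppose that $i$ is not lost and is active at level $j$.
By Proposition \ref{prop:floor}(3), each such pair $(D,x)$ gives an element $\rho(\tx)+\bbZ b$ of $T_D$.
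For a fixed $D$, these elements are distinct for distinct $(i,x)$, by (ii).
Hence
\[
\sum_{D\in\mathcal F_j}\#T_D\ \ge\ \sum_iN_i^{(j)},
\]
where the sum on the right is over the indices which are not lost and are active at level $j$.

By Proposition \ref{prop:floor}(2), the coset $\rho(\tx)+\bbZ b$ has two incidences on the floors of $D$.
It is contained in $S_i^{(j+1)}$, so these incidences are counted by $N_i^{(j+1)}$.
Distinct pairs $(D,x)$ give disjoint sets of incidences, since either the floors or the cosets differ.
Thus $N_i^{(j+1)}\ge2N_i^{(j)}$.
It follows that $N_i^{(j)}\ge2^j$ for $j\le d_i-2$, and therefore
\[
\sum_{j=0}^{r-2}\sum_{D\in\mathcal F_j}\#T_D\ \ge\sum_{i\text{ not lost}}\ \sum_{j=0}^{d_i-2}2^j\ =\sum_{i\text{ not lost}}\bigl(2^{d_i-1}-1\bigr).
\]
Together with \eqref{eq:genus} and \eqref{eq:lost}, this proves the theorem.
\end{proof}

\subsection{Conclusion of the proof}

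\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:chain}, there is a chain of length $r-1$ with $A_0=A$.
Its last member has dimension $n-r+1$.
In case (a), Proposition \ref{prop:group} shows that every parametrized curve $D$ in $A_{r-1}$ satisfies
\[
g(D)-1\ \ge\ 2^{(n-r-1)/2}\ \ge\ 2^{(r+1)/2}\,2^{r-1}\ \ge\ (r-1)2^{r-1}.
\]
In case (b), the simplicity of $A_{r-1}$ gives
\[
g(D)-1\ \ge\ n-r\ \ge\ r(2^{r-1}-1).
\]
So \eqref{eq:gamma} holds in both cases.

Let $K_Z\subset\bbC$ be a finitely generated extension of $K_0^{(0)}$ over which $Z$ is defined.
Take a very general point $(x_1,\dots,x_m)\in Z$, so that it is generic over $K_Z$.
Then $x_i$ has transcendence degree $r_i$ over $K_Z(x_1,\dots,x_{i-1})$.
Replacing $K_Z$ by $K_0^{(0)}$, or omitting some of the earlier points, can only increase this degree.
Omit the points with $r_i\le1$, and put $d_i=\min(r_i,r)$ for the others.
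Let $C$ be the normalization of a curve of geometric genus at most $g$ through the points.
All these data are defined over some field $K\subset\bbC$, and Theorem \ref{thm:chain} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:family}]
Let $m-1$ be the number of fixed points in the statement.
Let $Z\subset A^m$ be the closure of the set of $m$-tuples of points lying on a member of the family.
It is irreducible and is interpolated in genus $g$.
Since $Z$ is invariant under permutations of the factors, we have $r_1\ge\dots\ge r_m$.
If $r_m\ge r$, then Theorem \ref{thm:main} gives $g-1\ge m(2^{r-1}-1)$, contrary to the choice of $m$.
So $r_m<r$.
The locus in question is contained in a general fiber of $Z\to Z_{m-1}$, which has dimension $r_m$.
\end{proof}

\subsection{Sharpness}\label{subsec:sharp}
Let $r=2$, and let $L$ be an ample line bundle on a resolution of a surface $X\subset A$.
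The dimension of $|eL|$ and the genus of its general member are both asymptotic to $e^2L^2/2$.
So the coefficient $1$ in Corollary \ref{cor:X} is optimal for every surface $X$.

For general $r$, let $D$ be a very general hyperelliptic curve of genus $n=r2^{r-1}$.
Let $X$ be the image of $D^r$ in its Jacobian, and let $m=2e+1$ with $e\ge1$.
Given $m$ general points of $D^r$, their images in $(\bbP^1)^r$ lie on a curve
\[
z\longmapsto\bigl(z,\phi_2(z),\dots,\phi_r(z)\bigr),
\]
where the $\phi_a$ are general rational functions of degree $e$.
The preimage of this curve in $D^r$ is a fiber product of $r$ double covers of $\bbP^1$ with disjoint branch loci.
So it is irreducible, and by the Riemann--Hurwitz formula its genus $g$ satisfies
\[
g-1=2^{r-1}\Bigl((n+1)\bigl(1+(r-1)e\bigr)-2\Bigr)\ \le\ r^24^{r-1}m.
\]
Thus, for this $X$, the optimal coefficient in Corollary \ref{cor:X} lies between $2^{r-1}-1$ and $r^24^{r-1}$.

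\end{document}
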